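\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Qb{\bar{\mathbb{Q}}}
\def\de{\mathcal{D}}
\def\LL{\mathcal{L}}
\def\YY{\mathcal{Y}}
\def\uh{\underline{H}}
\def\trdeg{\operatorname{trdeg}}

\begin{document}

\title{Roitman's theorem over fields of finite transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonzero holomorphic $i$-form prevents the $0$-cycles of a smooth projective variety from being supported in dimension $<i$, over any algebraically closed field of transcendence degree $\geq i$ over $\Q$. For varieties defined over $\Qb$, transcendence degree $i-1$ suffices, which is the least value allowed by the Bloch-Beilinson conjectures. The cycles are detected by Kerr's reduced higher Abel-Jacobi invariants, which we evaluate in terms of $G$-functions.
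\end{abstract}

\maketitle

\section{\textbf{Introduction}}

How large a subvariety of a smooth projective variety $X$ is needed to carry all of its $0$-cycles? Call a cycle class \emph{supported on} a closed subset $Y$ if it restricts to zero on $X\setminus Y$. Over $\C$, the theorem of Mumford and Roitman (\cite{Mu}, \cite{Ro}, \cite{BS}) says that when $X$ has a nonzero holomorphic $i$-form, no $Y$ of dimension $<i$ supports all of $CH_0(X)$. The proof requires a point of transcendence degree $i$ over a field of definition of $X$ and $Y$. If the ground field $k$ has finite transcendence degree, then $X$ and $Y$ may already involve all the transcendentals there are, and no such point exists.

Some condition on $k$ is certainly expected. (Chow groups and homology groups have $\Q$-coefficients throughout, $k$ is algebraically closed of characteristic zero, $\trdeg$ is taken over $\Q$, and $\Qb\subset\C$.) If $\trdeg k=d$, the Bloch-Beilinson conjectures predict that the filtration on $CH_0(X)$ has no graded pieces beyond the $(d+1)^{\text{st}}$, and that a general linear section of dimension $d+1$ supports every $0$-cycle. For $X$ defined over $\Qb$, Kerr \cite[Prop.~3.1]{Ke1} verifies the first prediction for the Hodge-theoretic filtration $\LL^{\bullet}$ of Lewis \cite{Le}:
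\begin{equation}\label{term}
Gr_{\LL}^{i}CH_0(X_k)=0\quad\text{if}\quad\trdeg k<i-1.
\end{equation}
So the critical case is $\trdeg k=i-1$. Here a cycle spreads out over a base with no holomorphic $i$-forms, and only its higher Abel-Jacobi invariant can be nonzero. The explicit quotient $\chi_i$ of this invariant introduced in \cite{Ke1} is given by membrane integrals modulo periods, and its nonvanishing is a problem in transcendence.

Our main result (Corollary \ref{roitman}, a special case of Theorem \ref{main}) is the following.

\medskip
\noindent\emph{Let $X$ be a smooth projective variety over $k$ with $H^0(X,\Omega^i_X)\neq0$, where $i\geq2$. Assume that $\trdeg k\geq i$, or that $\trdeg k=i-1$ and $X$ is defined over $\Qb$. Then $CH_0(X\setminus Y)$ is an infinite-dimensional $\Q$-vector space, for every closed subset $Y\subset X$ of dimension $<i$.}
\medskip

\noindent No conjecture is assumed, and $Y$ is allowed to be defined over $k$ in both cases. There is a version for families of cycles of any dimension. We also prove that \eqref{term} is sharp for every $X/\Qb$ with a nonzero holomorphic $i$-form and algebraic K\"unneth components, and that in the critical case $\chi_i$ already has infinite-dimensional image (Theorem \ref{length}).

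Earlier work is concentrated on $i=2$ and on products. Following examples of Schoen \cite{Sc}, Nori and Bloch, it was shown by Green, Griffiths and Paranjape \cite{GGP} that a surface over a number field with $p_g>0$ has nonzero Albanese kernel over $\overline{\Q(x)}$; see also Kahn \cite{Ka}. M.~Saito \cite{Sa} refined this for filtrations whose definition includes \'etale cohomology, and treated the higher graded pieces assuming a conjecture of Beilinson and the generalized Hodge conjecture. Exterior products of cycles are detected in \cite{RS} and \cite{Ke2}. In \cite[\S16]{Ke1}, $\chi_2$ is shown to be nonzero on products of two elliptic curves by means of a theorem of Schneider and, in the general case, a conjecture of Waldschmidt. We need no product structure, and the conclusion about supports is, as far as we know, new even for surfaces.

The cycles we use come from generic points of hypersurface sections. The use of such sections goes back to Griffiths \cite{Gr}, and the idea of choosing them over a number field by Hilbert irreducibility comes from \cite{Te} and \cite{GGP}. We take the section close to one with a node. On the vanishing cycle, the invariant is then an integral over a Lefschetz thimble, which is essentially a value of a $G$-function. A theorem of Bombieri shows that these values cannot all lie in a finite-dimensional $\Q$-vector space, so that nothing needs to be known about the periods of $X$. Applying Bombieri's theorem at many points at once in order to get rid of unknown constants is an idea of Baldi, Binyamini and Urbanik \cite{BBU}, with a precursor in \cite{DZ}. The remaining point is to show that no cycle on $Y$ can have the same invariant. For this we vary the embedding of the function field of the section into $k$.

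We should say what is not proved. Our results all concern nonvanishing, and the vanishing predicted by Bloch and Beilinson in the Chow group itself is untouched. The method also does not reach varieties over a field of transcendence degree exactly $i-1$ which do not descend to $\Qb$. Finally, we do not prove Mumford's theorem in the form asserting that no symmetric power of $X$ surjects onto the cycle classes of degree zero.

Part 1 (\S\S2--4) sets up the invariant and studies its values. Part 2 (\S\S5--7) contains the proof of the main result, and Part 3 (\S\S8--9) gives applications. We shall often use the fact that the base change map $CH_m(U_K)\to CH_m(U_{K'})$ is injective, for any variety $U$ and any extension of fields $K\subset K'$ (\cite[appendix to Lecture 1]{Bl}).

\part{The invariant and its values}

\section{\textbf{A differential character for every cycle}}

The invariant $\chi_i$ is defined on $\LL^iCH_0$. We need an extension of it to all cycles, and even to Deligne classes not known to be algebraic.

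Let $X$ be a smooth connected projective variety of dimension $n$ over $\Qb$. Fix integers $m\geq0$ and $i\geq2$, and set
\[
t:=i-1,\qquad q:=n-m.
\]
(For $0$-cycles, take $m=0$.) Let $\omega$ be a closed $C^\infty$ form of type $(m+i,m)$ on $X(\C)$, and let $\Lambda\subset\C$ be the $\Q$-span of its periods. This is finite-dimensional.

We suppress powers of $2\pi\sqrt{-1}$. The Deligne cohomology $H^r_{\de}(M,\Q(q))$ of a complex manifold $M$ is then computed by triples
\[
(a,b,c)\in C^r(M,\Q)\oplus F^q\mathcal{A}^r(M)\oplus C^{r-1}(M,\C),\qquad
\mathrm{D}(a,b,c)=(da,\,db,\,b-a-dc),
\]
where $C^\bullet$ denotes smooth singular cochains and $\mathcal{A}^\bullet$ denotes $C^\infty$ forms. For $M$ projective there is an exact sequence
\begin{equation}\label{deligne}
H^{2q-1}(M,\C)\longrightarrow H^{2q}_{\de}(M,\Q(q))\longrightarrow Hg^q(M)\longrightarrow0,
\end{equation}
where $Hg^q$ denotes rational Hodge classes. Algebraic cycles have Deligne classes, which vanish off their supports. Pullback and push-forward respect cycle classes and \eqref{deligne}. They commute with each other in a transversal Cartesian square of smooth projective varieties, both composites being induced by the same correspondence. See \cite{EV}, \cite{Ja}.

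When $V$ is smooth projective and $\xi\in H^{2q}_{\de}(X\times V,\Q(q))$ has Hodge class $[\xi]$, the class $pr_{V*}([\xi]\cup\omega)$ is of type $(i,0)$. We write $\xi^*\omega$ for the holomorphic form representing it.

\begin{prop}\label{char}
To each complex manifold $V$ and each $\xi\in H^{2q}_{\de}(X\times V,\Q(q))$ one can attach a $\Q$-linear map
\[
\widehat{\xi}:\ Z^{top}_{t}(V)\longrightarrow\C/\Lambda
\]
on smooth $t$-cycles, additive in $\xi$, with the following properties.

(i) It commutes with pullback along holomorphic maps $V'\to V$.

(ii) If $V$ is projective, then $\widehat{\xi}(\partial\Gamma)=\int_\Gamma\xi^*\omega$ for every $i$-chain $\Gamma$.

(iii) If $V$ is projective and $\xi$ is the image of $\beta\in H^{2q-1}(X\times V,\C)$, then
$\widehat{\xi}(\gamma)=\pm\langle pr_{V*}(\beta\cup\omega),\gamma\rangle$.
\end{prop}

\begin{proof}
Choose a smooth $(2q-i)$-cycle $\sigma$ on $X$, with coefficients in $\Lambda$, which is Poincar\'e dual to $\omega$. Then there is a current $\theta$ such that
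\[
\int_X\omega\wedge\psi=\int_\sigma\psi+\theta(d\psi)\qquad\text{for all }\psi\in\mathcal{A}^{2q-i}(X).
\]
For a form $b$ on $X\times V$, let $b/\omega$, $b/\sigma$, $b/\theta$ be the forms on $V$ obtained by applying $\int_X\omega\wedge(\cdot)$, $\int_\sigma(\cdot)$, $\theta$ in the $X$-variables, the differentials of these variables being written first. We have
\begin{equation}\label{slant}
b/\omega-b/\sigma=(db)/\theta+(-1)^i\,d(b/\theta).
\end{equation}
Moreover $b\in F^q$ implies $b/\omega\in F^i$, because $\omega$ pairs only with forms of type $(q-i,q)$. For a cocycle $(a,b,c)$ representing $\xi$, put
\[
\widehat{\xi}(\gamma):=(-1)^i\Big(c(\sigma\times\gamma)+\int_\gamma b/\theta\Big)\mod\Lambda.
\]
Rational cochains take values in $\Lambda$ on the product of $\sigma$ with a rational chain. So if $(a,b,c)=\mathrm{D}(a',b',c')$, the expression in parentheses is congruent to
\[
\int_\gamma b'/\sigma+\int_\gamma(db')/\theta=\int_\gamma b'/\omega .
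\]
This is zero, since $b'/\omega\in F^i\mathcal{A}^{i-1}(V)=0$. Thus $\widehat{\xi}$ is well-defined, and (i) is clear. For (iii), use the cocycle $(0,0,\beta)$. For (ii), note that $\sigma\times\partial\Gamma=(-1)^i\partial(\sigma\times\Gamma)$ and $dc=b-a$. Together with \eqref{slant} and $db=0$, this gives
\[
\widehat{\xi}(\partial\Gamma)\equiv\int_\Gamma b/\sigma+\int_\Gamma(b/\omega-b/\sigma)=\int_\Gamma b/\omega.
\]
The form $b/\omega$ is closed and of type $(i,0)$, hence holomorphic, and so equals $\xi^*\omega$.
\end{proof}

Let $S/\Qb$ be smooth projective of dimension $t$. It has no holomorphic $i$-forms, so by (ii) the functional $\widehat{\xi}$ factors through $H_t(S)$. As in \cite{Ke1}, write $\uh_t(\eta_S)\subseteq H_t(S)$ for the classes which, for every divisor $D/\Qb\subset S$, have a representative in $S\setminus D$. Applying (i) to the inclusion $S\setminus D\subset S$, we find that
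\begin{equation}\label{vertical}
\widehat{\xi}=0\ \text{ on }\ \uh_t(\eta_S),\quad\text{if $\xi$ is the class of a cycle on $X\times D$.}
\end{equation}

\begin{rem}\label{compare}
Take $m=0$, and let $z\in\LL^iCH_0(X_k)$ have spread $\xi$ over $S$. By \cite[(11.1)]{Ke1}, $\chi_i(z)$ is the functional on $\uh_t(\eta_S)$ whose $\omega$-component sends $\gamma$ to $\int_\Gamma\omega$, where $\Gamma$ bounds the $t$-cycle swept out on $X$ by $\xi$ along $\gamma$. This is $\widehat{\xi}(\gamma)$. Indeed, passing to a generically finite cover of $S$ and using \eqref{vertical}, we may assume that $\xi$ is a combination of graphs of morphisms $x_j:S\to X$, with multiplicities $m_j$. Then $\widehat{\xi}(\gamma)=\widehat{\Delta}_X(\sum m_jx_{j*}\gamma)=\int_\Gamma\omega$ by (i) and (ii).
\end{rem}

\section{\textbf{Integrals over thimbles}}

In this section and the next, we are given the following data over $\Qb$: a smooth connected projective variety $W$ of dimension $i$, a holomorphic $i$-form $\alpha$ on $W$, a morphism $f:W\to\P^1$, and a nondegenerate critical point $P$ of $f$ with $f(P)=0$ and $\alpha(P)\neq0$. Put $S_\tau:=f^{-1}(\tau)$.

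Completing squares and extracting square roots of units, we obtain \'etale coordinates $z_1,\ldots,z_i$ at $P$, defined over $\Qb$, in which $f=\sum z_j^2$. For small $\tau\neq0$ and a choice of $\sqrt{\tau}$, the thimble and the vanishing cycle are
\[
\Gamma_\tau:=\{z=\sqrt{\tau}\,v\ :\ v\in\R^i,\ |v|\leq1\},\qquad\delta_\tau:=\partial\Gamma_\tau\subset S_\tau.
\]
We are interested in the function
\[
I(\tau):=\int_{\Gamma_\tau}\alpha,
\]
on which the choice of square root has no effect beyond a sign. Its derivative is given by the Gelfand-Leray formula
\begin{equation}\label{GL}
I'(\tau)=\int_{\delta_\tau}\frac{\alpha}{df},
\end{equation}
in which $\alpha/df$ is a holomorphic $t$-form on $S_\tau$.

Recall that a \emph{$G$-function} is a series $\sum g_r\tau^r$ with coefficients in a number field, which satisfies a linear differential equation over $\Qb(\tau)$ and the following growth condition: for some $C$, the conjugates of $g_r$ and a common denominator of $g_0,\ldots,g_r$ are all bounded by $C^{r+1}$.

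\begin{lem}\label{Gfun}
We have $I(\tau)=\kappa\,\tau^{i/2}g(\tau)$, where $\kappa$ is the volume of the unit ball in $\R^i$ and $g$ is a $G$-function with $g(0)\neq0$. Either $g$ is rational, or it has no meromorphic continuation to all of $\C$.
\end{lem}

\begin{proof}
Write $\alpha=h\,dz_1\wedge\cdots\wedge dz_i$, where $h=\sum h_az^a$ is an algebraic power series with $h_0\neq0$. Integrating term by term gives the formula, with
\[
g_r=\sum_{|a|=r}h_{2a}M_a,\qquad
M_a:=\frac{1}{\kappa}\int_{|v|\leq1}v^{2a}\,dv=\frac{\prod_{j=1}^i1\cdot3\cdots(2a_j-1)}{(i+2)(i+4)\cdots(i+2r)}.
\]
By Eisenstein's theorem (see \cite{Sf} for several variables), the $h_a$ lie in a number field, their conjugates grow at most exponentially in $|a|$, and $N^{|a|+1}h_a$ is integral for some $N\geq1$. As $0<M_a\leq1$, the growth condition reduces to a bound for the denominators of the $M_a$.

Let $p^s$ be an odd prime power. It divides at least $r/p^s-i$ of the factors in the numerator of $M_a$. It divides at most $r/p^s+1$ of the factors in the denominator, and none if $p^s>2r+i$. Similarly $2^s$ divides at most $r/2^{s-1}+1$ factors of the denominator, and none if $2^s>2r+i$. Hence
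\[
4^r\operatorname{lcm}(1,2,\ldots,2r+i)^{i+1}
\]
is a common denominator for all $M_a$ with $|a|\leq r$, and it grows exponentially.

By \eqref{GL}, $I'$ satisfies a Picard-Fuchs equation over $\Qb(\tau)$. The Gauss-Manin connection being regular, $g$ satisfies an equation over $\Qb(\tau)$ with only regular singular points on $\P^1$. If $g$ is meromorphic on $\C$, it therefore has finitely many poles and moderate growth at $\infty$, and is rational.
\end{proof}

\section{\textbf{An input from transcendental number theory}}

We need two results from the literature. The first is the case of linear relations in Bombieri's principle of global relations (\cite{Bo}; \cite[Introduction, Theorem E, and VII.5.2]{An}).

\medskip
\noindent\emph{Let $L$ be a number field, and let $y_1,\ldots,y_r\in L[[x]]$ be $G$-functions, linearly independent over $\Qb(x)$. For a place $v$ of $L$, let $R_v$ be their least $v$-adic radius of convergence. Consider those $\xi\in L^*$ for which there is a nonzero $(\lambda_j)\in L^r$ such that $\sum\lambda_jy_j(\xi)=0$ in $L_v$ at every place with $|\xi|_v<\min(1,R_v)$. These $\xi$ have bounded height, and so are finite in number.}
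\medskip

The second is Hilbert's irreducibility theorem with strong approximation (\cite{Ek}, \cite{Mo}). We use the word ``thin'' in the sense of \cite[\S9]{Se}.

\medskip
\noindent\emph{Let $v_0$ be a place of a number field $L$. The complement of a thin subset of $L$ is dense in the ad\`eles of $L$ away from $v_0$.}

\begin{prop}\label{trans}
Let $\Lambda'\subset\C$ be any finite-dimensional $\Q$-vector space, and $L_0\subset\C$ a number field. There is a number field $L\supseteq L_0$ with the following property. For every thin set $\Theta\subset L$ and every $\epsilon>0$, there exists $\tau\in L\setminus\Theta$ with
\[
0<|\tau|<\epsilon\quad\text{and}\quad I(\tau)\notin\Lambda'.
\]
\end{prop}

\begin{proof}
We may assume that $L_0$ contains the coefficients of $g$. Put $r:=\dim_\Q\Lambda'+1$.

Consider first any number field $L\subset\C$ and thin set $\Theta\subset L$. Let $v_0$ be the place given by the inclusion in $\C$. The set of $a\in L^*$ such that $j^2/a\in\Theta$ for some $j\in\{1,\ldots,r\}$ is thin. Outside it, strong approximation provides infinitely many nonzero algebraic integers $a$ with $|a|_v<1$ at all archimedean places $v\neq v_0$. These tend to $\infty$ in $\C$, since the ring of integers is discrete in $L\otimes\R$. Their inverses form an infinite sequence of elements $\xi\in L^*$, tending to $0$ in $\C$, such that
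\begin{equation}\label{xi}
j^2\xi\notin\Theta\ \ (1\leq j\leq r),\qquad|\xi|_v\geq1\ \text{ at all places }v\neq v_0.
\end{equation}

\emph{Case 1: $g$ is not rational.} Take $L=L_0$. By Lemma \ref{Gfun}, the largest disc about $0$ on which $g$ is meromorphic has finite radius $R$. For the $G$-functions $y_j(x):=g(j^2x)$ the corresponding radii $R/j^2$ are distinct. Hence the $y_j$ are linearly independent over $\C(x)$: in a relation, the function of largest index would be continued beyond its disc.

Suppose that the $r$ numbers
\[
I(j^2\xi)=\pm\kappa\,\xi^{i/2}j^i\,y_j(\xi)
\]
all lie in $\Lambda'$. Then they are linearly dependent over $\Q$, and so are the $y_j(\xi)$. This relation holds at $v_0$, which by \eqref{xi} is the only place to be considered in Bombieri's theorem. So it can occur for only finitely many $\xi$. For any other sufficiently small $\xi$, one of the numbers $\tau=j^2\xi$ is as required.

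\emph{Case 2: $g$ is rational.} The finite-dimensional space $\kappa^{-1}\Lambda'\cap\Qb$ lies in a number field $L_1\supseteq L_0$. Let $e$ be the degree of the nonconstant rational function $x^ig(x)^2$, and choose $L\supseteq L_0$ with $[L:\Q]>2e[L_1:\Q]$. Take a small $\xi$ satisfying \eqref{xi}. It has modulus $<1$ under the given embedding of $L$ and under at most one other, so $[L:\Q(\xi)]\leq2$. If $I(\xi)$ were in $\Lambda'$, then $\xi^ig(\xi)^2\in L_1$, whence $[\Q(\xi):\Q]\leq e[L_1:\Q]$. This is impossible, and we take $\tau=\xi$.
\end{proof}

\part{Cycles which are not supported in small dimension}

\section{\textbf{Galois groups and vanishing cycles}}

Let $T$ be a nonempty open subset of an affine space over a number field $L\subset\C$, and let $\rho:\pi_1^{\text{\'et}}(T)\to GL_N(\Q_\ell)$ be a continuous representation. A point of $T(L)$ determines a homomorphism $\operatorname{Gal}(\Qb/L)\to\pi_1^{\text{\'et}}(T)$ up to conjugacy. Call the point \emph{full} if the two groups have the same image under $\rho$. Since a compact $\ell$-adic Lie group has open Frattini subgroup, one has the following.

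\begin{lem}[{\cite[\S10.6]{Se}, \cite{Te}}]\label{full}
The points of $T(L)$ which are not full form a thin set. In particular, full points exist.
\end{lem}

For us, $\rho$ will be a sum of (Tate-twisted) cohomology groups of smooth projective families over $T$. At a full point, a Galois-invariant class is then invariant under the topological monodromy, and a Galois-stable subspace is stable under it.

In view of \eqref{vertical}, we want to move $\delta_\tau$ off every divisor. When $S_\tau$ is a curve this is automatic. In general it is a condition on $\tau$.

\begin{lem}\label{move}
In the situation of \S3, assume that $P$ is the only singular point of $S_0$ and that the data are defined over $L$. Let $\tau\in L^*$ be sufficiently small. If the image of $\operatorname{Gal}(\Qb/L)$ on $H^t(S_\tau,\Q_\ell)$ contains the local monodromy about $0$, then $\delta_\tau\in\uh_t(\eta_{S_\tau})$.
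\end{lem}

\begin{proof}
Write $S=S_\tau$ and $\delta=\delta_\tau$. By Lemma \ref{Gfun}, $I'(\tau)\neq0$ for small $\tau\neq0$. Let $D\subset S$ be a divisor; adding its conjugates, we may assume it is defined over $L$. We have to show that $\delta$ annihilates
\[
N:=\ker\{H^t(S)\to H^t(S\setminus D)\}.
\]
The space $N\otimes\Q_\ell$ is Galois-stable, so $N$ is stable under the Picard-Lefschetz transformation $x\mapsto x\pm\langle x,\delta\rangle\delta^\vee$. Here $\delta^\vee$ is the Poincar\'e dual of $\delta$. If $\langle x,\delta\rangle\neq0$ for some $x\in N$, it follows that $\delta^\vee\in N$, which means that $\delta$ comes from $H_t(D)$. But the class of $\alpha/df$ restricts on $D$ to an element of $F^tH^t(D,\C)$, and this group is zero since $\dim D<t$ (\cite[8.2.4]{De2}). By \eqref{GL} we would have $I'(\tau)=0$.
\end{proof}

\section{\textbf{The critical transcendence degree}}

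Let $X$ and $W$ be smooth connected projective varieties, with $\dim X=n$. We regard a class $\zeta\in CH^{n-m}(X\times W)$ as a family of $m$-cycles on $X$, and write $\zeta(x)\in CH_m(X_k)$ for its member at $x\in W(k)$. It induces a map
\[
\zeta^*:\ H^m(X,\Omega^{m+i}_X)\longrightarrow H^0(W,\Omega^i_W).
\]

\begin{prop}\label{critical}
Suppose that $X$, $W$, $\zeta$ are defined over $\Qb$, that $\dim W=i\geq2$, and that $\zeta^*\neq0$. Let $\trdeg k=i-1$, and let $Y\subset X_k$ be closed of dimension $<m+i$. Then there is a point $x\in W(k)$ such that $\zeta(x)$ is not supported on $Y$.
\end{prop}

The proof occupies this section. As before, $t=i-1$ and $q=n-m$.

\subsection*{The pencil}
The image of $\zeta^*$ is defined over $\Qb$. So we can choose $\omega$ as in \S2 such that $\alpha:=\zeta^*\omega$ is nonzero and defined over $\Qb$. Take $P\in W(\Qb)$ with $\alpha(P)\neq0$, and embed $W$ in a projective space. By Bertini's theorem, a general quadric $F$ singular at $P$ cuts out on $W$ a divisor whose only singularity is an ordinary double point at $P$. Let $G$ be a general quadric.

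Blow up $W$ along the smooth locus $F=G=0$ and pull back $\zeta$; it suffices to prove the proposition for the blow-up. Then $f=F/G$ is a morphism with connected fibers, and we are in the situation of \S3 and Lemma \ref{move}. By Proposition \ref{char}(i) and (ii),
\begin{equation}\label{value}
\widehat{\zeta|_{X\times S_\tau}}\,(\delta_\tau)=\widehat{\zeta}(\partial\Gamma_\tau)=I(\tau)\quad\text{in }\C/\Lambda.
\end{equation}

\subsection*{The spread of $Y$}
Put $B:=\P^t$, and identify $k$ with an algebraic closure of $\Qb(B)$. Enlarging $Y$, we may assume that it is defined over $\Qb(B)$ and has pure dimension $m+t$. Resolving the components of its closure in $X\times B$ gives a smooth projective (possibly disconnected) variety $\YY/\Qb$ of pure dimension $m+2t$, with maps
\[
X\overset{\mu}{\longleftarrow}\YY\overset{\nu}{\longrightarrow}B.
\]
Let $B^\circ\subset B$ be a dense open set over which $\nu$ is smooth. The fibers over $B^\circ$ have dimension $m+t<m+i$, so for reasons of type
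\begin{equation}\label{fibers}
\mu^*\omega\ \text{ restricts to zero on }\ \nu^{-1}(b),\quad\text{for all }b\in B^\circ(\C).
\end{equation}
Note that $\mu^*\omega$ need not vanish on $\YY$. Thus a cycle supported on $Y$ may well have a nonzero character, and we have to choose $x$ with $Y$ in mind.

\subsection*{Embeddings into $k$}
A finite map $S_\tau\to B$ embeds $\Qb(S_\tau)$ in $k$, and we shall let this map vary. Take a very ample line bundle $A$ on $W$, and put $E:=H^0(W,A)^{\oplus(t+1)}$. A nonzero $\phi\in E$ defines a map to $B$, away from the common zeros of its components. Let $T\subset\A^1\times E$ be the set of pairs $(\tau,\phi)$ such that

(a) $S_\tau$ is smooth;

(b) $\phi$ has no zero on $S_\tau\cup\{P\}$, and $\phi(P)\in B^\circ$;

(c) $\phi:S_\tau\to B$ is transversal to $\nu$.

\noindent These conditions define an open set, which is nonempty by Kleiman's transversality theorem for the action of $GL_{t+1}$. Over $T$ we have the smooth projective family
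\[
Z_{\tau,\phi}:=S_\tau\times_B\YY\ \subset\ W\times\YY,
\]
of relative dimension $m+2t$.

\begin{lem}\label{ambient}
A Hodge class on $Z_{\tau,\phi}$ which is invariant under the monodromy of this family is the restriction of a Hodge class on $W\times\YY$.
\end{lem}

\begin{proof}
Consider the triples $(x,y,\phi)\in W\times\YY\times E$ such that the vector $\phi(x)\in A_x^{\oplus(t+1)}$ lies on the line determined by $\nu(y)$. Since $A$ is globally generated, they form a vector bundle $\mathcal{V}$ over $W\times\YY$. The total space of our family is the open subset of $\mathcal{V}$ where $(f(x),\phi)\in T$. By the global invariant cycle theorem \cite[4.1.1]{De1}, an invariant class extends to a smooth compactification of $\mathcal{V}$. Hence it comes from $H^*(\mathcal{V})=H^*(W\times\YY)$. If it is a Hodge class, it comes from a Hodge class, because polarizable Hodge structures are semisimple.
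\end{proof}

\subsection*{The choice of $x$}
Let $L_0$ be a number field over which all of the algebraic data above are defined. Let $L$ be the field given by Proposition \ref{trans} for $\Lambda'=\Lambda$. Apply Lemma \ref{full} over $L$ to the representation on
\[
H^t(S_\tau,\Q_\ell)\ \oplus\ H^{2t}(Z_{\tau,\phi},\Q_\ell(t)),
\]
and pick a full point $(\tau_1,\phi)\in T(L)$. From now on $\phi$ is fixed. The curve $T\cap(\A^1\times\{\phi\})$ contains a full point, so its fundamental group has the same image as that of $T$. By Lemma \ref{full} for this curve, $(\tau,\phi)$ is a full point of $T$ for all $\tau\in L$ outside a thin set.

Choose a ball $U\subset B^\circ(\C)$ about $\phi(P)$. For small $\tau$, the map $\phi$ is defined on $\Gamma_\tau$ and sends it into $U$. By Proposition \ref{trans} and Lemma \ref{move}, we can therefore find $\tau\in L$ such that $(\tau,\phi)$ is full and
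\begin{equation}\label{choice}
\phi(\Gamma_\tau)\subset U,\qquad\delta_\tau\in\uh_t(\eta_{S_\tau}),\qquad I(\tau)\notin\Lambda.
\end{equation}
Write $S=S_\tau$, $\delta=\delta_\tau$, $Z=Z_{\tau,\phi}$. Let $p:Z\to S$ be the projection, and denote the map $Z\to\YY\to X$ also by $\mu$. As $A$ is ample, $\phi:S\to B$ is finite and surjective. Choose an embedding $\Qb(S)\hookrightarrow k$ over $\Qb(B)$, and let $x\in S(k)\subset W(k)$ be the resulting point.

\subsection*{The computation}
Suppose that $\zeta(x)$ is supported on $Y$. By injectivity of base change, this already holds over the field $L(S)$. The generic fiber of $p$ is proper and surjective over $Y_{L(S)}$, so every cycle on $Y_{L(S)}$ is pushed forward from it. Taking closures, we obtain a class $w\in CH^t(Z)$ \emph{defined over $L$}, and a cycle $\zeta_D$ on $X\times D$ for some divisor $D\subset S$, such that
\begin{equation}\label{relation}
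\zeta|_{X\times S}=(\mu,p)_*w+\zeta_D\quad\text{in }CH^q(X\times S).
\end{equation}
The cohomology class of $w$ is Galois-invariant, hence monodromy-invariant because $(\tau,\phi)$ is full. By Lemma \ref{ambient} and \eqref{deligne}, the Deligne class of $w$ can be written as
\[
u|_Z+\beta,\qquad u\in H^{2t}_{\de}(W\times\YY,\Q(t)),\quad\beta\in H^{2t-1}(Z,\C).
\]
This divides the right-hand side of \eqref{relation} into three terms. We show that the character of each vanishes on $\delta$.

\emph{The term $\zeta_D$.} This follows from \eqref{vertical} and \eqref{choice}.

\emph{The term $(\mu,p)_*\beta$.} By Proposition \ref{char}(iii) and the projection formula, the value is
\[
\pm\big\langle p_*(\beta\cup\mu^*\omega),\,\delta\big\rangle.
\]
The manifold $\nu^{-1}(U)$ deformation retracts onto a fiber of $\nu$, so $\mu^*\omega$ is exact on it by \eqref{fibers}. Hence $\mu^*\omega$ is exact on $p^{-1}(S_U)$, where $S_U:=S\cap\phi^{-1}(U)$. Push-forward commutes with restriction to open sets, so $p_*(\beta\cup\mu^*\omega)$ vanishes in $H^t(S_U,\C)$. Since $\delta\subset S_U$, the value is zero.

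\emph{The term $(\mu,p)_*(u|_Z)$.} Let $\xi\in H^{2q}_{\de}(X\times W\times B,\Q(q))$ be the push-forward of $u$ along
\[
W\times\YY\longrightarrow X\times W\times B,\qquad(x',y)\longmapsto(\mu(y),x',\nu(y)).
\]
Let $\iota=(\mathrm{id},\phi)$; this is a map to $W\times B$ defined on an open subset of $W$ containing $S$ and $\Gamma_\tau$. By (c), the displayed map is transversal to $\mathrm{id}_X\times\iota|_S$, and their fiber product is $Z$. Therefore $(\mu,p)_*(u|_Z)$ is the pullback of $\xi$ to $X\times S$. By Proposition \ref{char}(i) and (ii), its value on $\delta$ is
\[
\widehat{\xi}\big(\partial\,\iota_*\Gamma_\tau\big)=\int_{\iota_*\Gamma_\tau}\xi^*\omega.
\]
The holomorphic form $\xi^*\omega$ on $W\times B$ has class $(\mathrm{id}_W\times\nu)_*([u]\cup\mu^*\omega)$. By \eqref{fibers}, this class restricts to zero on $W\times\{b\}$ for $b\in B^\circ(\C)$, and hence so does the form. But $B$ is a projective space, so every holomorphic form on $W\times B$ is pulled back from $W$. Thus $\xi^*\omega=0$, and the value is zero.

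By \eqref{value}, the value on $\delta$ of the left-hand side of \eqref{relation} is $I(\tau)$. So $I(\tau)\in\Lambda$, contrary to \eqref{choice}. This proves Proposition \ref{critical}. \qed

\section{\textbf{Arbitrary ground fields}}

One further transcendental allows us to specialize any variety to one defined over $\Qb$.

\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic zero, and let $X$, $W$ be smooth connected projective varieties over $k$, with $\dim X=n$. Let $m\geq0$ and $i\geq2$, and suppose that $\zeta\in CH^{n-m}(X\times W)$ induces a nonzero map
\[
\zeta^*:\ H^m(X,\Omega_X^{m+i})\longrightarrow H^0(W,\Omega^i_W).
\]
Assume either

(i) $\trdeg k\geq i$, or

(ii) $\trdeg k=i-1$, and $X$, $W$, $\zeta$ are defined over $\Qb$.

\noindent Then for every closed $Y\subset X$ of dimension $<m+i$, the classes $\zeta(x)$, $x\in W(k)$, span an infinite-dimensional subspace of $CH_m(X\setminus Y)$.
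\end{thm}

\begin{proof}
By the Lefschetz hyperplane theorem, we may replace $W$ by a general linear section of dimension $i$, defined over $\Qb$ in case (ii). Suppose that the span is finite-dimensional. Adding finitely many $m$-dimensional subvarieties to $Y$, we may then assume that \emph{every} $\zeta(x)$ is supported on $Y$. In case (ii) this contradicts Proposition \ref{critical}.

In case (i), choose a subfield $K\subset k$, finitely generated over $\Qb$ and of transcendence degree $s\geq i$, over which $X$, $W$, $Y$, $\zeta$ are defined. Spread them out over a smooth variety $M/\Qb$ with function field $K$. After shrinking $M$, the families $X$ and $W$ are smooth and projective with connected fibers, $Y$ and the components of $\zeta$ are flat, and $\zeta^*$ is nonzero on every fiber.

Blow up a point $o\in M(\Qb)$, and let $R\subset K$ be the local ring at the generic point of the exceptional divisor. This is a discrete valuation ring whose residue field $K_0$ has transcendence degree $s-1\geq i-1$. The closed fibers over $R$ are obtained from $X_o$, $W_o$, $Y_o$, $\zeta_o$ by extending scalars from $\Qb$ to $K_0$. Apply Proposition \ref{critical} to an algebraically closed subfield of $\bar{K}_0$ of transcendence degree $i-1$. By injectivity of base change, this gives $x_o\in W_o(\bar{K}_0)$ such that $\zeta_o(x_o)$ is not supported on $Y_o$.

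Since $W$ is smooth over $R$, the point $x_o$ lifts to the strict henselization of $R$. So it lifts to some $x\in W(R')$, where $R'$ is a discrete valuation ring dominating $R$ in a finite extension $K'\subset k$ of $K$. By assumption, $\zeta(x)$ vanishes in $CH_m((X\setminus Y)_k)$, and hence in $CH_m((X\setminus Y)_{K'})$. The specialization homomorphism of \cite[\S20.3]{Fu} for the scheme $(X\setminus Y)_{R'}$ sends this class to $\zeta_o(x_o)\neq0$, a contradiction.
\end{proof}

Taking $m=0$, $W=X$ and $\zeta=\Delta_X$, we obtain the result announced in the introduction.

\begin{cor}\label{roitman}
Let $X/k$ be smooth, connected and projective, with $H^0(X,\Omega^i_X)\neq0$ for some $i\geq2$. Assume that $\trdeg k\geq i$, or that $\trdeg k=i-1$ and $X$ is defined over $\Qb$. Then $CH_0(X\setminus Y)$ is infinite-dimensional for every closed $Y\subset X$ of dimension $<i$.
\end{cor}

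\part{Applications}

\section{\textbf{The length of the filtration}}

Let $X$ again be defined over $\Qb$. In order to place our cycles in $\LL^i$, we make the following assumption.

\medskip
\noindent$(\mathrm{K}_i)$\quad There is a correspondence $\pi\in CH^n(X\times X)$ such that $\pi^*$ is zero on $H^j(X)$ for $j<i$ and is the identity on $H^i(X)$.
\medskip

\noindent For $i=2$ this always holds, by Murre's construction of the Picard projector \cite{Mr}. It holds for every $i$ when the K\"unneth components of the diagonal are algebraic. This is so for complete intersections in projective space, abelian varieties, curves, surfaces, and products of these.

\begin{thm}\label{length}
Let $i\geq2$, and let $X/\Qb$ satisfy $(\mathrm{K}_i)$ and $H^0(X,\Omega^i_X)\neq0$. For an algebraically closed field $k\subset\C$,
\[
\dim_\Q Gr^i_{\LL}CH_0(X_k)=
\begin{cases}
0&\text{if }\trdeg k<i-1,\\
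\infty&\text{if }\trdeg k\geq i-1.
\end{cases}
\]
If $\trdeg k=i-1$, the image of $\LL^iCH_0(X_k)$ under $\chi_i$ is infinite-dimensional.
\end{thm}

\begin{proof}
The vanishing is \eqref{term}. The map $\chi_i$ factors through $Gr^i_{\LL}$, and $Gr^i_{\LL}$ injects under extension of $k$ (\cite[Cor.~11.3 and \S3]{Ke1}). So it is enough to prove the last assertion.

Correspondences respect $\LL^\bullet$ \cite{Le}. The group $Gr^j_{\LL}$ embeds in an extension of two groups on which $\pi_*$ acts through $H^{2n-j}(X)$ (\cite[(4.5)]{Ke1}), and this action is zero for $j<i$. Replacing $\pi$ by a power, we may therefore assume that $\pi_*CH_0(X_k)\subseteq\LL^i$.

Let $W\subset X$ be a general linear section of dimension $i$, and let $\zeta$ be the family with $\zeta(x)=\pi_*[x]$. Then $\zeta^*\neq0$ on holomorphic $i$-forms. Choose $\omega$ and a pencil as at the beginning of \S6.

For $z\in\LL^iCH_0(X_k)$ with spread over $S$, the values of the $\omega$-component of $\chi_i(z)$ on $\uh_t(\eta_S)$ form a finite-dimensional subspace $V(z)\subset\C/\Lambda$. It does not depend on $S$, because $\uh_t(\eta_{S'})\to\uh_t(\eta_S)$ is surjective for a generically finite cover $S'\to S$ (by transfer). Thus $V(z)$ depends only on $\chi_i(z)$, and $V(z+z')\subseteq V(z)+V(z')$. If the image of $\chi_i$ were finite-dimensional, all the $V(z)$ would lie in $\Lambda'/\Lambda$ for a single finite-dimensional $\Lambda'\supseteq\Lambda$.

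By Proposition \ref{trans} and Lemmas \ref{full} and \ref{move}, there is a small algebraic $\tau$ with $\delta_\tau\in\uh_t(\eta_{S_\tau})$ and $I(\tau)\notin\Lambda'$. Any embedding $\Qb(S_\tau)\hookrightarrow k$ over $\Qb$ gives a point $x$. By \eqref{value} and Remark \ref{compare}, $V(\zeta(x))$ contains $I(\tau)$, a contradiction.
\end{proof}

\begin{example*}
Let $X\subset\P^{n+1}_{\Qb}$ be any smooth hypersurface of degree $\geq n+2$, with $n\geq2$. All $0$-cycles of degree zero lie in $\LL^n$. Over fields of transcendence degree $\leq n-2$, all their invariants vanish. Over the algebraic closure of $\Q(x_1,\ldots,x_{n-1})$, the membrane integrals $\chi_n$ detect infinitely many independent classes.
\end{example*}

\section{\textbf{Affine varieties and elliptic $K3$ surfaces}}

Since $Y$ is arbitrary in Corollary \ref{roitman}, that result has a consequence in commutative algebra.

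\begin{cor}
Let $X/k$ be smooth, connected and projective, of dimension $n\geq2$ and positive geometric genus. Assume that $\trdeg k\geq n$, or that $\trdeg k=n-1$ and $X$ is defined over $\Qb$. Let $U\subset X$ be any nonempty affine open set. Then the points of $U$ which are not set-theoretic complete intersections in $U$ are Zariski dense. Moreover $U$ has a vector bundle of rank $n$ with no nowhere vanishing section.
\end{cor}

\begin{proof}
The points with nonzero class in $CH_0(U)$ are dense. Otherwise $CH_0$ of a smaller nonempty open set would vanish, contrary to Corollary \ref{roitman}. Such a point $x$ cannot be the only common zero of $n$ functions on $U$, since a multiple of $[x]$ would then be zero.

By Serre's splitting theorem, the class of $\mathcal{O}_x$ in $K_0(U)$ is $[\mathcal{F}]-[\mathcal{O}_U^{\oplus n}]$ for a vector bundle $\mathcal{F}$ of rank $n$. Then $c_n(\mathcal{F})=(-1)^{n-1}(n-1)!\,[x]\neq0$ (\cite[Example 15.3.1]{Fu}), so every section of $\mathcal{F}$ has a zero.
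\end{proof}

We finish with a question from \cite[\S17]{Ke1}. Let $f:\mathcal{E}\to\P^1$ be an elliptic $K3$ surface over $\Qb$. On a smooth fiber $E_\tau$ with $\tau\in\Qb$, take a very general point $p$ and an algebraic point $o$, and form the $0$-cycle $\mathcal{Z}_\tau=(p)-(o)$ on $\mathcal{E}$. Kerr asks (for Picard rank $20$) whether its higher Abel-Jacobi invariant is nonzero, and observes that computing $\chi_2$ leads to an irrationality problem for membrane integrals. We can settle this for infinitely many fibers, in any Picard rank.

\begin{prop}
If $f$ has a fiber of type $I_b$ with $b\geq1$, then $\chi_2(\mathcal{Z}_\tau)\neq0$ for infinitely many $\tau\in\Qb$.
\end{prop}

\begin{proof}
Place this fiber over $0$. Its nodes are nondegenerate critical points of $f$, and the holomorphic $2$-form $\omega/\Qb$ vanishes nowhere. So \S\S3--4 apply with $W=\mathcal{E}$ and $\alpha=\omega$. As $E_\tau$ is a curve, $\delta_\tau\in\uh_1(\eta_{E_\tau})$. The thimble $\Gamma_\tau$ is a membrane bounding $\delta_\tau$ on $\mathcal{E}$, so that $\chi_2(\mathcal{Z}_\tau)$ takes the value $I(\tau)\in\C/\Lambda$ on $\delta_\tau$. By Proposition \ref{trans}, this is nonzero for a sequence of algebraic $\tau$ tending to $0$.
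\end{proof}

\end{document}
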